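# Hyperbolic attractors and arbitrary return maps in Taylor-Couette flow with modulated cylinder speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The three-dimensional Navier-Stokes equations are studied between rigid cylinders whose rotation rates vary periodically in time, with stress-free end plates and no body force. For every sufficiently narrow gap, we prove that in a tall enough annulus the map advancing the flow by one period can approximate any smooth finite-dimensional map, while the Reynolds numbers stay below a fixed bound. In particular, for an open set of modulations the flow has a uniformly hyperbolic attractor that is chaotic in the sense of Devaney, and whose statistics are given exactly by unstable periodic orbits (UPOs). The proof needs no computer assistance. Its main ingredient is that an interval of rigid rotation can cancel a chosen Taylor-vortex mode.

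## 1. Introduction

Ruelle & Takens (1971) proposed that irregular fluid motion takes place on a strange attractor, and the Taylor-Couette experiment of Gollub & Swinney (1975) soon lent support to this view. The older suggestion of Hopf (1948), that recurrent motions hold the key to turbulence statistics, has since been pursued by computing UPOs and fitting weights to them (Pughe-Sanford et al. 2023; Page et al. 2024).

Wang et al. (2024) brought both ideas together in counter-rotating Taylor-Couette flow. They fitted a one-dimensional map to simulation data, showed that this map is chaotic, and estimated its probability density through a conjugacy with a tent map. As they point out, their argument does not establish Devaney chaos for the Navier-Stokes solutions themselves.

Rigorous results are available for other kinds of driving. Vakulenko (2015, 2019) realised arbitrary hyperbolic dynamics in convection models with tailored spatial inhomogeneities, and Torres de Lizaur (2022) did so for inviscid flow on manifolds of high dimension. Cadiot (2026) gave a computer-assisted proof of a transverse homoclinic orbit in a symmetry class of Kolmogorov flow. That result concerns a steady body force and provides a chaotic invariant set, which is not shown to attract. Strange attractors under random body forces are treated in arXiv:2612.39488 and 2612.39534.

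Here the fluid is driven by the two cylinder speeds alone. We prove that periodic modulation of these speeds produces any prescribed finite-dimensional return map, to any accuracy, on an open set of three-dimensional velocity fields. Devaney chaos and a UPO formula for the statistics then follow for the Navier-Stokes system itself. To our knowledge, this is the first proof of a chaotic attractor for flow between rigid rotating cylinders. Two ideas are borrowed: generating hyperbolic chaos by modulating a pattern-forming system (Kuptsov, Kuznetsov & Pikovsky 2012), and building general maps from polynomial shears (Turaev 2003).

We formulate the problem and state the main result in §2, and verify its hypotheses for narrow gaps in §3. The cancellation mechanism is established in §4. It yields elementary operations on vortex amplitudes in §5, which are assembled into arbitrary maps in §6. Attractors and statistics are the subject of §7, and §8 concludes.

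## 2. Modulated driving for the Taylor-Couette system

With the gap width and the viscous time as units, the velocity obeys

$$\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla p+\nabla^2\mathbf v,\qquad\nabla\cdot\mathbf v=0$$

in $r_i<r<r_o=r_i+1$, $0<z<H$. The radius ratio is $\eta=r_i/r_o$. On the cylinders, $\mathbf v=R_i(t)\hat{\boldsymbol\theta}$ and $\mathbf v=R_o(t)\hat{\boldsymbol\theta}$. The end plates are impermeable and stress-free, which is equivalent to taking mirror-symmetric flows of axial period $2H$. No azimuthal symmetry is imposed. The letters $C$ and $c$ denote positive constants.

Let $D=\partial_r$ and $D_*=D+1/r$. Each smooth solution of $\partial_tV=DD_*V$ gives a laminar flow $V\hat{\boldsymbol\theta}$, whose wall values are the cylinder speeds. We call it a *protocol*. Holding a Couette profile $Ar+B/r$ fixed is a *wait*. A *switch* between Couette profiles $V_1$ and $V_2$ is the protocol

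$$V=V_1+\sum_{n\ge0}\chi^{(n)}(t)Y_n(r),\qquad Y_0=V_2-V_1,\quad DD_*Y_n=Y_{n-1},$$

with $Y_n=DY_n=0$ at $r_i$ for $n\ge1$ (Laroche, Martin & Rouchon 2000). Here $\chi$ is a fixed function, equal to 0 for $t\le0$ and to 1 for $t\ge1$, with $|\chi^{(n)}|\le C^{n+1}n!^{3/2}$. Since $|Y_n|\le C^{n+1}/(2n)!$, the series converges to a smooth solution, which reaches $V_2$ exactly at $t=1$. All our protocols are finite sequences of switches and waits.

The deviation $x=\mathbf v-V\hat{\boldsymbol\theta}$ satisfies

$$\dot x=\mathcal L_Vx+Q(x,x).$$

Here $\mathcal L_0=-S$, with $S$ the Stokes operator, and $Q$ is symmetric and bilinear with $\langle Q(x,x),x\rangle=0$. The phase space $X\subset H^{7/4}$ is the domain of $S^{7/8}$. By standard parabolic theory (Henry 1981), the solution map of a protocol is holomorphic near $x=0$ in the complexification of $X$. We call its derivative at 0 the *propagator*. For steady $V$, the operator $\mathcal L_V$ is sectorial with compact resolvent, so spectral bounds give semigroup bounds both in $X$ and in the energy norm.

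Propagators preserve the Fourier *sectors*. The admissible axial wavenumbers are the multiples of $\pi/H$, but it is convenient to let $k$ vary continuously. The axisymmetric sector $k>0$ consists of the fields $(u\cos kz,\ v\cos kz,\ -k^{-1}D_*u\sin kz)$, and sector 0 contains only a swirl $v(r)$. With $L=k^2-DD_*$, the linearised equations are

$$L\dot u=-L^2u+2k^2Vv/r,\qquad\dot v=-Lv-(D_*V)u,\tag{2.1}$$

with $u=Du=v=0$ on the walls. The energy is $\|x\|^2=k^{-2}\langle Lu,u\rangle+\|v\|^2$, with radial weight $r$.

Let $\lambda$ and $v_1$ be the first Dirichlet eigenvalue and eigenfunction of $-DD_*$, and put $\omega=k/\sqrt{k^2+\lambda}$. The terms of (2.1) containing $V$ have norm $O(\omega)$. Sectors with small or large $k$ are therefore uniformly damped. At rest, the least damped mode is the unit vector $\mathbf e=(0,v_1)$, with rate $\lambda+k^2$. It is simple, because $\|Lu\|^2/\langle Lu,u\rangle$ attains that value only at $u=v_1$, which violates $Du=0$.

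We say that $\eta$ has a *classical onset* if there are a Couette profile $V_0$ and numbers $\rho_c,k_c>0$ such that the flows $\rho V_0$ have three properties.

* **(H1)** In sector $k_c$, for $0\le\rho\le\rho_c$, a real simple eigenvalue $\sigma(\rho,k_c)$ lies strictly to the right of the remaining spectrum. At $\rho_c$ it satisfies $\sigma=0$ and $\partial_\rho\sigma>0$, and all other axisymmetric sectors are stable.
* **(H2)** For $\rho$ near $\rho_c$, all non-axisymmetric modes are stable, whatever their axial wavenumber.
* **(H3)** The Landau constant $\Gamma=\langle\psi,2Q(\phi,w)\rangle$ is non-zero. Here $\phi$ and $\psi$ are the critical mode and its adjoint, $\langle\psi,\phi\rangle=1$, and $w=-\mathcal L^{-1}Q(\phi,\phi)$.

**Theorem 1.** *Every $\eta$ sufficiently close to 1 has a classical onset.*

**Theorem 2.** *Let $\eta$ have a classical onset. There are a constant $R_*$ and heights $H_N$ such that the following holds for each $N$ and every $H>H_N$ outside a countable set. Let $f:\mathbb R^N\to\mathbb R^N$ be smooth, let $B\subset\mathbb R^N$ be a ball, and let $\ell\ge1$. For any prescribed accuracy there are smooth periodic speeds with $|R_i|,|R_o|\le R_*$, and affine coordinates $(y,\zeta)\in\mathbb R^N\times Z$ on $X$, in which the period map $\Phi$ is defined on $B\times\{\|\zeta\|\le1\}$ and agrees there with*

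$$(y,\zeta)\longmapsto(f(y),0)$$

*to that accuracy in $C^\ell$.*

## 3. Narrow gaps imply a classical onset

The ingredients of this section are classical, and we include proofs in the form needed. Define $\mathcal W(u,v)=(k^2L^{-1}v,u)$, where $L^{-1}$ carries Dirichlet conditions. This operator is symmetric, has norm $\omega$, and satisfies $\langle\mathcal Wx,x\rangle=2\langle u,v\rangle$. The following lemma holds for every $\eta$ and in the planar limit.

**Lemma 1.** *The largest eigenvalue $s(y)$ of $-S+y\mathcal W$ is simple and strictly increasing for $y\ge0$. For $y>0$ its eigenvector has $u,v>0$. For large $y$, $s(y)\ge\omega y-Cy^{1/2}$.*

*Proof.* The function $s$ is convex and even. For $y>0$ we have $s(y)>s(0)$, since $\langle\mathcal W\mathbf e,\mathbf e\rangle=0$ and $\mathbf e$ is not an eigenvector. Hence $s$ is strictly increasing, and $L+\sigma$ is positive definite for $\sigma=s(y)$.

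The inverse $G$ of $(L+\sigma)L$, with $u=Du=0$ on the walls, is positive (Velte 1966; Yudovich 1966). Indeed, let $(L+\sigma)Lu\ge0$ with $u\not\equiv0$. Then $Lu$ cannot be negative between two of its zeros, so it is negative at most on two intervals adjoining the walls. On these, integration from the zero Cauchy data gives $u>0$. On the remaining interval the maximum principle does the same.

Maximising the quadratic form over $u$ gives $y^2k^2\langle v,Gv\rangle\le\langle(L+\sigma)v,v\rangle$, with equality for eigenvectors. If $v$ changed sign, $|v|$ would violate this inequality. So every eigenvector has $v$ of one sign, which forces simplicity, and $u=yk^2Gv$.

Finally, the form of $\mathcal W$ attains $\omega$ at $(\omega v_1,v_1)/\sqrt2$. Cutting off the first component within a distance $h$ of the walls changes this quotient by $O(h)$, and gives a dissipation $O(h^{-1})$. Take $h=y^{-1/2}$. ∎

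To prove Theorem 1, take $V_0=r_o^2/r-r/2$, so that $D_*V_0=-1$ and $2V_0/r=2r_o^2/r^2-1$. In the coordinate $r-r_i\in[0,1]$, the coefficients of the perturbation equations extend smoothly to zero curvature $\varkappa=1/r_i$. At $\varkappa=0$ the axisymmetric operator is $-S+\rho\mathcal W$, the Bénard problem with Rayleigh number $\rho^2$. We treat this limit first.

### 3.1. The critical wavenumber

Uniqueness of $k_c$ was proved with computer assistance by Jeng & Hassard (1999); see also Bian et al. (2026). We also need non-degeneracy, and obtain both from a classical sine series (Chandrasekhar 1961).

Set $b=k^2/\pi^2$ and $\mathcal R=\rho^2/\pi^4$. By Lemma 1, the leading neutral mode is even about mid-gap. It solves $L^2u=\rho k^2v$, $Lv=\rho u$. Integration by parts shows that, for odd $m$, the $m$th sine coefficient of $u$ is proportional to $m/d_m$, where

$$d_m=(m^2+b)^2-\frac{\mathcal Rb}{m^2+b}.$$

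The condition $Du=0$ becomes $\sum m^2/d_m=0$. For $\mathcal R\le20$, we have $d_m>0$ when $m\ge3$, and also $d_1>0$ when $b\ge3$. The even neutral modes with $\mathcal R\le20$ therefore correspond to the zeros, in $0<b<3$, of

$$\Xi=\mathcal Rb-(1+b)^3-\frac{1+b}{\Sigma},\qquad\Sigma=\sum_{m=3,5,\dots}\frac{m^2}{d_m}.$$

Clearly $\Xi_{\mathcal R}>0$, and $\Xi<0$ at $\mathcal R=0$. At $b=1$ we have $\Sigma\ge0.81(\pi^2/8-1)>1/6$, so $\Xi(1,20)>0$. The critical value thus satisfies $\mathcal R_c<20$.

For $b\le3$, $\mathcal R\le20$ and $m\ge3$, with primes denoting $b$-derivatives,

$$d_m\ge(m^2+b)^2-5,\qquad0<d_m'\le2(m^2+b),\qquad d_m''>0.$$

Hence $d_m'/d_m<1/4$, which gives $\Sigma'<0$ and $\Sigma''\le\Sigma/8$. Moreover $\Sigma\ge\frac9{16}(\pi^2/8-1)>1/8$. It follows that $((1+b)/\Sigma)''\ge-(1+b)$, and so $\Xi''\le-5(1+b)$.

The function $\Xi(\cdot,\mathcal R_c)$ is non-positive and strictly concave, so it has only one zero. There the neutral curve has second derivative $-\Xi''/\Xi_{\mathcal R}>0$. Lemma 1 also gives $\partial_\rho\sigma>0$.

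### 3.2. The Landau constant

We use the argument of Yudovich (1967). At $\varkappa=0$ we may take $\psi=\phi$, and energy conservation gives $2\langle Q(\phi,w),\phi\rangle=-\langle Q(\phi,\phi),w\rangle$. Therefore

$$\Gamma=\langle Q(\phi,\phi),\mathcal L^{-1}Q(\phi,\phi)\rangle.$$

The operator $\mathcal L$ is negative definite in sectors 0 and $2k_c$, which contain $Q(\phi,\phi)$. The mean swirl of $Q(\phi,\phi)$ is $-\frac12D(uv)\not\equiv0$. Thus $\Gamma<0$.

### 3.3. Non-axisymmetric modes

For a mode $e^{\mathrm i(m\theta+kz)}$ put $\alpha=m\varkappa$, and treat $\alpha$ as continuous. In the frame of the inner cylinder, the operator depends smoothly on $(\alpha,k,\varkappa,\rho)$ for $(\alpha,k)\ne0$, down to $\varkappa=0$. In that limit

$$\operatorname{Re}\langle\mathcal Lx,x\rangle=-\|\nabla x\|^2+2\rho\operatorname{Re}\langle u,v\rangle.$$

We need a quantitative form of a result of Busse (1972). Let $a^2=\alpha^2+k^2$, $\alpha=a\cos\vartheta$, $L_a=a^2-D^2$ and $\mathcal D(u)=a^{-2}\|L_au\|^2$. The wall-parallel velocity has component $\mathrm iDu/a$ along the wavevector and a component $v_\perp$ across it. Split $u=u_e+u_o$ into even and odd parts, with dissipations $\mathcal D_e$ and $\mathcal D_o$. Completing the square in $v_\perp$ gives

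$$-\operatorname{Re}\langle\mathcal Lx,x\rangle\ge\mathcal D(u)-\rho^2\sin^2\!\vartheta\,\langle u,L_a^{-1}u\rangle-\frac{4\rho|\cos\vartheta|}{a}\|Du_e\|\,\|u_o\|,$$

where the discarded square is $\|L_a^{1/2}(v_\perp-\rho\sin\vartheta\,L_a^{-1}u)\|^2$.

Let $\rho=\rho_c$. Axisymmetric stability gives $\rho^2\langle u_e,L_a^{-1}u_e\rangle\le\mathcal D_e$. The sine series and $\min(4+b)^3/b=108$ give $\rho^2\langle u_o,L_a^{-1}u_o\rangle\le\frac{20}{108}\mathcal D_o$. By Wirtinger's inequality,

$$a^2\mathcal D_e\ge(4\pi^2+2a^2)\|Du_e\|^2,\qquad a^2\mathcal D_o\ge(4\pi^2+a^2)^2\|u_o\|^2.$$

Using $(1+2t)(1+t)^2\ge8t$ with $t=a^2/4\pi^2$, and $\rho^2<20\pi^4$, we obtain the lower bound

$$\cos^2\!\vartheta\,\mathcal D_e+\tfrac{22}{27}\mathcal D_o-2\sqrt{5/8}\,|\cos\vartheta|\sqrt{\mathcal D_e\mathcal D_o}.$$

Since $22/27>5/8$, restoring the square yields

$$\operatorname{Re}\langle\mathcal Lx,x\rangle\le-c\cos^2\!\vartheta\,\|\nabla x\|^2.\tag{3.1}$$

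### 3.4. Small curvature

Energy decays uniformly for large $a$. It also does for small $a$, because incompressibility gives $\|u\|\le Ca\|x\|$. By (3.1), §3.1 and compactness, all modes outside a small neighbourhood of $(\alpha,k)=(0,k_c)$ remain stable for small $\varkappa$ and $\rho$ near $\rho_c$.

Inside that neighbourhood only one simple eigenvalue $\sigma$ can cross the imaginary axis. It is real for $\alpha=0$, and its neutral curve retains a unique non-degenerate minimum, which defines the perturbed $(k_c,\rho_c)$. Lemma 1 and continuity now give (H1), and §3.2 gives (H3).

By conjugation and axial reflection, $\operatorname{Re}\sigma$ is even in $\alpha$. By (3.1), its second $\alpha$-derivative is negative at $\alpha=0$, and this persists. Hence $\operatorname{Re}\sigma(\alpha,k)\le\sigma(0,k)-c\alpha^2$. Non-axisymmetric modes have $|\alpha|\ge\varkappa$, so (H2) holds. This proves Theorem 1.

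## 4. Rigid rotation implies cancellation

In this section $\eta$ is arbitrary. A *pulse* switches from rest to the rigid rotation $V=\Omega r/2$, waits for a time $T$, and switches back. During the wait, (2.1) reads

$$\dot x=(-S+\Omega\mathcal J)x,\qquad\mathcal J(u,v)=(k^2L^{-1}v,-u),$$

where $\mathcal J$ is skew with norm $\omega$. If $U_\uparrow$ and $U_\downarrow$ are the propagators of the switches, the gain of the mode $\mathbf e$ is

$$F(k,T,\Omega)=\langle\mathbf e,U_\downarrow e^{T(-S+\Omega\mathcal J)}U_\uparrow\mathbf e\rangle.$$

It is real-analytic in $k,T>0$ and extends to an entire function of $\Omega$.

**Lemma 2.** *For every $k>0$ there is a real $\Omega$ for which $F$ changes sign as a function of $T$.*

*Proof.* We first show that, for real $\Omega$, every real eigenvalue of $-S+\Omega\mathcal J$ satisfies

$$\sigma\le-c|\Omega|^{2/3}.\tag{4.1}$$

A real unit eigenvector has $-\sigma=\langle Sx,x\rangle\ge\lambda$. Therefore

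$$\|u\|_{H^2}+\|v\|_{H^1}\le C|\sigma|^{1/2},\qquad\|u\|_{H^1}+\|v\|\le C.$$

Suppose $\|v\|^2\le1/2$. Then $k^2/2\le\langle Lu,u\rangle\le\|Lu\|\|u\|$, so $\|u\|\ge c|\sigma|^{-1/2}$. Pairing $(L+\sigma)v=-\Omega u$ with $u$ gives $|\Omega|\|u\|^2\le C|\sigma|^{1/2}+|\sigma|\|u\|$, and hence $|\Omega|\le C|\sigma|^{3/2}$.

Suppose instead $\|v\|^2>1/2$. Cut off and mollify $v$ at the scale $c|\sigma|^{-1/2}$. This gives $\tilde v\in H_0^2$ with $\|\tilde v-v\|\le\|v\|/2$, $\|\tilde v\|_{H^1}\le C|\sigma|^{1/2}$ and $\|\tilde v\|_{H^2}\le C|\sigma|$. Pairing $(L+\sigma)Lu=k^2\Omega v$ with $\tilde v$ again gives $|\Omega|\le C|\sigma|^{3/2}$. This proves (4.1).

Now assume that the lemma fails, and put $\mathsf p(\Omega)=\limsup_{T\to\infty}T^{-1}\log|F|$. The Laplace transform of $F$ is meromorphic, with poles only at eigenvalues. The spectral expansion shows that $\mathsf p$ is the largest real part of a pole, or $-\infty$ if there is none. For a function of one sign, a finite abscissa of convergence is a singular point of the transform (Landau's theorem; Widder 1941, chapter II). So for real $\Omega$, $\mathsf p(\Omega)$ is a real eigenvalue or $-\infty$, and (4.1) gives $\mathsf p(\Omega)\le-c|\Omega|^{2/3}$.

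We transfer this bound to imaginary $\Omega$ by subharmonicity, in the spirit of Vesentini (1968). On a closed upper half-disc,

$$T^{-1}\log|F|-\omega\operatorname{Im}\Omega$$

is subharmonic and at most $C/T$, by the energy inequality. Bound its value at $\mathrm iy$ by its boundary average with respect to harmonic measure. Let $T\to\infty$ using Fatou's lemma, and then let the radius tend to infinity. We find

$$\mathsf p(\mathrm iy)-\omega y\le-\frac c\pi\int_{\mathbb R}\frac{y|\Omega|^{2/3}}{y^2+\Omega^2}\,\mathrm d\Omega=-2c\,y^{2/3}.\tag{4.2}$$

However, multiplying $v$ by $\mathrm i$ conjugates $-S+\mathrm iy\mathcal J$ to $-S+y\mathcal W$. By Lemma 1, the coefficient of $e^{s(y)T}$ in $F$ is analytic in $y\ge0$. It is non-zero at $y=0$, and hence at arbitrarily large $y$. For these values $\mathsf p(\mathrm iy)=s(y)\ge\omega y-Cy^{1/2}$, contradicting (4.2). ∎

Fix such an $\Omega$ for $k=k_c$, and omit it from the notation. The pulse is also selective in wavenumber.

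**Lemma 3.** *There is an interval $I$ about $k_c$ such that the following holds for all but countably many $H$. For each admissible $k\in I$ there is a compact interval of durations at whose ends $F(k,\cdot)$ has opposite signs, and on which $F(k',\cdot)\neq0$ for every other admissible $k'\in I$.*

*Proof.* Let $T_0$ be a zero of $F(k_c,\cdot)$ of odd order $d$. By Weierstrass preparation, near $(k_c,T_0)$ the function $F$ is a non-vanishing multiple of a real monic polynomial $\mathcal P(k,T)$ of degree $d$ in $T$. For each nearby $k$, this polynomial has a sign-changing root near $T_0$.

Let $\operatorname{Res}(k,k')$ be the resultant of $\mathcal P(k,\cdot)$ and $\mathcal P(k',\cdot)$. Then $\operatorname{Res}(k_c,k')=\pm\mathcal P(k',T_0)^d$. This is not identically zero. Indeed, $F(\cdot,T_0)$ is analytic on $k>0$, and it tends to $e^{-\lambda(T_0+2)}>0$ as $k\to0$, since the coupling in (2.1) is $O(\omega)$.

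Consequently, for every $\varrho\ne1$ near 1, the function $k\mapsto\operatorname{Res}(k,\varrho k)$ is non-zero at $k_c$ and has isolated zeros. Take $I$ small, and discard those $H$ for which an admissible wavenumber is such a zero for some rational $\varrho$. For the remaining $H$, distinct admissible wavenumbers in $I$ have no common root. ∎

## 5. Operations on vortex amplitudes

Assume a classical onset. The pulses start at rest, so we first connect rest with the critical flow. Let $\phi(\rho)$ and $\psi(\rho)$ be the leading mode and its adjoint at $k_c$. For nearby $\rho$ and $\rho'$, the propagator $U$ of the switch satisfies $\langle\psi(\rho'),U\phi(\rho)\rangle\ne0$, by continuity. Pass from $\rho_cV_0$ to rest in small steps separated by long waits. By (H1), each wait acts as a multiple of the projection on the leading mode, up to a small relative error. This *descent* therefore sends $\phi$ to a field with non-zero component along $\mathbf e$. An *ascent*, sending $\mathbf e$ to a field with non-zero component along $\phi$, is built in the same way.

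Choose $\gamma>0$, shrink $I$, and put $V_\pm=(\rho_c\pm\beta)V_0$ with $\beta$ small. We can arrange the following.

* For $k\in I$, the leading eigenvalues $\sigma^\pm(k)$ of $V_\pm$ are real and simple, with $|\sigma^\pm|\le\gamma/10$. We denote their modes and adjoints by $\phi^\pm$ and $\psi^\pm$.
* The rest of these sectors, and the sectors near 0 and $2k_c$, decay like $e^{-\gamma t}$. All other sectors are stable.
* The descent, the ascent, and the switches among $V_\pm$ and $\rho_cV_0$ have non-zero gain between leading modes for all $k\in I$.

Write the admissible wavenumbers in $I$ as $k_j=(n_0+j)\pi/H$, $j\in K$, with $n_0$ the integer nearest to $k_cH/\pi$. Given $J$, call the modes with $|j|\le J$ *registers*. Put $\sigma_0=\beta\,\partial_\rho\sigma(\rho_c,k_c)$. For small $\beta$ and then large $H$, the registers satisfy

$$0.99\,\sigma_0\le\pm\sigma_j^\pm\le1.01\,\sigma_0.$$

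Let $\Pi$ be the spectral projection of $\mathcal L_{V_+}$ onto the registers, and identify its range with $\mathbb R^{2J+1}$.

### 5.1. Linear operations

Let $P(\mathbf s)$ be the following protocol. It switches from $V_-$ to $\rho_cV_0$ and descends to rest. For each $i\in K$ it applies a pulse of duration $s_i$, taken from the interval that Lemma 3 assigns to $k_i$. Each pulse is preceded and followed by a rest of length $\tau$. Finally it ascends and switches to $V_+$.

As $\tau\to\infty$, uniformly in $\mathbf s$,

$$\langle\psi_j^+,P(\mathbf s)\phi_j^-\rangle=e^{-(|K|+1)(\lambda+k_j^2)\tau}\Big(A_j\prod_{i\in K}F(k_j,s_i)+o(1)\Big),\qquad A_j\ne0.$$

Fix $\tau$ large. By Lemma 3, this gain has strictly opposite signs on the two faces of the parameter box where $s_j$ is extreme.

A *block* waits a time $T$ at $V_+$, switches to $V_-$, waits $T$, applies $P(\mathbf s)$, and waits $T$ at $V_+$. Let $M$ be its propagator. On the complement of the sectors $j\in K$, $\|M\|\to0$ as $T\to\infty$. In sector $j$, split off the mode $\phi_j^+$. Then

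$$M_{11}=e^{(2\sigma_j^++\sigma_j^-)T}\big(m_j(\mathbf s)+o(1)\big),\qquad M_{12},\,M_{21},\,M_{22}=O(e^{-4\gamma T/5}),$$

where $m_j$ is a non-zero multiple of the gain above. For registers the exponential factor tends to infinity.

The Poincaré-Miranda theorem states that a continuous map on a box has a zero if each component has opposite signs on the corresponding pair of faces. For large $T$ we can therefore choose $\mathbf s$ so that $M_{11}$ takes any prescribed values on the registers and vanishes for the other $j\in K$. Thus, **for every real diagonal matrix $\Delta$, there are blocks with $M\to\Delta\Pi$ in norm.**

On the registers we may instead solve $M_{11}+M_{12}(1-M_{22})^{-1}M_{21}=1$, since the face conditions are the same. This gives *neutral blocks*. They satisfy $M\to\Pi$ and have the exact simple eigenvalue 1 in each register sector.

### 5.2. The cubic interaction

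Repeat a neutral block periodically. Let $\phi_j(t)$ and $\psi_j(t)$ be the periodic linear and adjoint solutions in register $j$, with $\langle\psi_j,\phi_j\rangle=1$. For $x=\sum a_i\phi_i$, the forcing $Q(x,x)$ lies in the damped sectors near 0 and $2k_c$. So $\dot w=\mathcal L_Vw+Q(x,x)$ has a unique periodic solution in those sectors. Define the cubic vector field

$$\mathcal C_j(a)=\oint\langle\psi_j,2Q(x,w)\rangle\,\mathrm dt.\tag{5.1}$$

For large $H$, wavenumber addition allows a monomial $a_{i_1}a_{i_2}a_{i_3}$ in $\mathcal C_j$ only if $j=i_1+i_2-i_3$ in some order.

**Lemma 4.** *For small $\beta$, then large $H$, then large $T$, the coefficient of $a_p^2a_q$ in $\mathcal C_j$ is non-zero for all registers with $p\ne q$ and $j=2p-q$. The choice of $\beta$ does not depend on $J$.*

*Proof.* Put $t=0$ at the start of the switch from $V_+$ to $V_-$. One period consists of growth on $[-2T,0]$, the switch, decay on $[1,T+1]$, and $P(\mathbf s)$. Normalise $\langle\psi_i^+,\phi_i(0)\rangle=1$. Since $M\to\Pi$, we have $\phi_i(0)\to\phi_i^+$ as $T\to\infty$.

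Propagate $\phi_i$ forwards from $t=0$, and $\psi_j$ backwards from $t=-T$, where it equals $e^{\sigma_j^+T}(\psi_j^++o(1))$. On each wait, the leading coordinate evolves exactly exponentially and is fixed by periodicity and the normalisation. The remainder decays at rate $\gamma$. With $t_*=\min(|t|,T)$ and $|a|\le1$, this gives

$$\|\phi_i\|\le Ce^{-0.99\sigma_0t_*},\qquad\|w\|\le Ce^{-1.98\sigma_0t_*},$$

$$\|\psi_j\|\le Ce^{1.01\sigma_0|t|}\quad(t\le0),\qquad\|\psi_j\|\le C\big(e^{1.01\sigma_0t}+e^{2.02\sigma_0T-\gamma(T-t)}\big)\quad(t\ge0).$$

The bound on $w$ follows from Duhamel's formula, as $\gamma>9\sigma_0$. The constant $C$ depends on the compact family $P(\mathbf s)$ but not on $T$.

The integrand of (5.1) is thus at most $C(e^{-\sigma_0|t|}+e^{-0.9\sigma_0T})$. As $T\to\infty$, (5.1) converges to the corresponding integral over $\mathbb R$ for the protocol equal to $V_+$ for $t\le0$ and to $V_-$ for $t\ge1$. In that integral $\phi_i$ is a pure leading mode for $t\le0$, and $\psi_j$ is a pure leading adjoint mode for $t\ge1$. The pulses no longer appear.

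Next let $H\to\infty$, so that $k_p,k_q,k_j\to k_c$. The monomial $a_p^2a_q$ arises in two ways. The harmonic $2k_p$ interacts with $\phi_q$, and the difference $|k_p-k_q|$ interacts with $\phi_p$. The first contribution tends to the second-harmonic contribution for a single mode $k_c$.

For the second, the axial forcing is antisymmetric in $(p,q)$ and tends to zero. The projected radial forcing and the coupling in (2.1) are $O(|k_p-k_q|)$. Only the swirl survives, and it tends to twice the mean swirl of a single mode. The identity

$$2\cos(k_p-k_q)z\,\cos k_pz=\cos k_jz+\cos k_qz$$

removes the factor two. The coefficient therefore tends to the integral for a single mode $k_c$.

Finally let $\beta\to0$. On the half-lines $t<0$ and $t>1$, the single-mode integrand is

$$(\Gamma+o(1))\,e^{2\sigma^\pm t}+O(e^{-\gamma|t|/2}),$$

uniformly in $\beta$. To see this, note that on $t<0$ the second-order field is exactly $e^{2\sigma^+t}(2\sigma^+-\mathcal L_{V_+})^{-1}Q(\phi^+,\phi^+)$. On $t>1$ it has the analogous form, up to a decaying transient and a factor tending to 1. The switch itself contributes $O(1)$. The integral is therefore $(\Gamma+o(1))/\sigma_0$, which is non-zero by (H3). ∎

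### 5.3. Shears

Call a polynomial map $\mathcal G$ of $\mathbb R^{2J+1}$ *realisable* if it has the following property. For every ball in the complexification of $X$, every accuracy, and all sufficiently small $\varepsilon$, some protocol from $V_+$ to $V_+$ has a solution map $\Phi$ for which $\varepsilon^{-1}\Phi(\varepsilon x)$ approximates $\mathcal G(\Pi x)$ to that accuracy on the ball.

Realisable maps are closed under composition. Cauchy's estimates upgrade the approximation to $C^\ell$. Every diagonal matrix is realisable by §5.1, because for a fixed block $\varepsilon^{-1}\Phi(\varepsilon x)\to Mx$.

**Lemma 5.** *For registers $p\neq q$ and $j=2p-q$, and any real $\mu$, the shear $a_j\mapsto a_j+\mu a_p^2a_q$, with the other registers unchanged, is realisable.*

*Proof.* Fix a neutral block from Lemma 4. At its start, write the state as $\sum a_i\phi_i+w(a)+\tilde x$, with $w(a)$ the periodic second-order field and $\tilde x$ in the stable subspace of $M$. Expanding the solution to third order shows that one block acts by

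$$a\mapsto a+\mathcal C(a)+O(|a|^4+|a|\|\tilde x\|+\|\tilde x\|^2),$$

$$\tilde x\mapsto M\tilde x+O(|a|^3+|a|\|\tilde x\|+\|\tilde x\|^2).$$

While the state is $O(\varepsilon)$, induction gives $\|\tilde x_n\|\le C(\varepsilon e^{-cn}+\varepsilon^3)$. So $a/\varepsilon$ follows Euler's scheme for $\dot a=\mathcal C(a)$ with step $\varepsilon^2$, up to a total error $O(\varepsilon)$ over $O(\varepsilon^{-2})$ steps. By Gronwall's inequality, $\lfloor t/\varepsilon^2\rfloor$ blocks reproduce the time-$t$ flow of $\mathcal C$ as $\varepsilon\to0$. The convergence is uniform for bounded complex data whose register coordinates lie in a compact set on which that flow exists.

Place linear blocks before and after these repetitions. The coordinates defined by $M$ and by $\Pi$ differ only by a non-zero factor in each register sector, and these factors can be absorbed in the linear blocks. We thus approximate the forward flow of any positive multiple of $\Delta^{-1}\mathcal C(\Delta a)$, for any invertible diagonal $\Delta$.

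Take $\Delta_p=\Delta_q=\Lambda$, $\Delta_j=\pm\Lambda^{-1}$, and all other entries 1. A monomial is multiplied by at most $\Lambda^4$. This power occurs only in component $j$, for monomials in $a_p$ and $a_q$. Among those, wavenumber addition leaves only $a_p^2a_q$. As $\Lambda\to\infty$, the field $\Lambda^{-4}\Delta^{-1}\mathcal C(\Delta a)$ therefore tends to a non-zero multiple of $a_p^2a_q\,\partial_{a_j}$, of either sign. Its flows are the required shears. ∎

## 6. Return maps assembled from shears

It remains to compose diagonal maps, which include erasing a register, with the shears of Lemma 5. All these maps are odd, so we begin by manufacturing constants.

Write $(a_0,a_1)=(a,b)$ and erase registers 2, 3 and 4. Three shears give

$$a_2=a_1^2a_0=ab^2,\qquad a_3=a_2^2a_1=a^2b^5,\qquad a_4=a_3^2a_2=a^5b^{12}.$$

Scaling $a_0$, and adding multiples of $a_1^2a_2$ and $a_2^2a_4$, then performs

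$$a\mapsto\tfrac12a+\tfrac23ab^4-\tfrac16a^7b^{16}.$$

This polynomial has value 1 and zero gradient at $(1,1)$. Registers $-1,-2,-3$ perform the mirror operation on $b$. The composite $\mathcal G_0$ acts on $(a_0,a_1)$ with a fixed point $(1,1)$ at which its derivative vanishes. Near that point its iterates converge to the constant $(1,1)$ in every $C^\ell$.

Reserve the $2N+3$ *data registers* $16,64,\dots,4^{2N+4}$, and take $J=2\cdot4^{2N+4}$. Suppose $a_0=a_1=1$. We can set every other non-data register to 1, by erasing it and applying one shear. For increasing $j\ge2$, use $(p,q)=(j-1,j-2)$, or $(j-3,j-6)$ if the first pair contains a data register. For decreasing $j<0$, use $(j+1,j+2)$.

Powers of 4 contain no three-term arithmetic progression. So for distinct data registers $j$ and $i$, both $(i+j)/2$ and $2i-j$ are registers holding 1, as are $j-1$ and $j-2$. The shears now include

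$$a_j\mapsto a_j+\mu a_i,\qquad a_j\mapsto a_j+\mu a_i^2,\qquad a_j\mapsto a_j+\mu.$$

Use $N$ data registers for the input $y$, another $N$ for the output, and three as workspace. The identity $4\xi\xi'=(\xi+\xi')^2-(\xi-\xi')^2$ lets the workspace multiply a partial product by any input. We can therefore accumulate any polynomial map $f(y)$ in the output registers. Copy it to the input registers, and erase everything except these and $a_0,a_1$. Call the resulting realisable map $\mathcal G_1$.

Take coordinates

$$x=\varepsilon\Big(\phi_0^++\phi_1^++\sum_{i=1}^Ny_i\,\phi^+_{4^{i+1}}+c\,\zeta\Big).$$

Here $\zeta$ ranges over the invariant complement $Z$ of the input modes, and $c$ is small enough to keep $(a_0,a_1)$ near $(1,1)$ for $\|\zeta\|\le1$. As $n\to\infty$, the realisable maps $\mathcal G_1\circ\mathcal G_0^n\circ\Pi$ converge in $C^\ell$ to $(f(y),0)$ on $B\times\{\|\zeta\|\le1\}$. Polynomials are dense in $C^\ell(B)$, so every smooth $f$ is covered.

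The protocol begins and ends at $V_+$, so it can be repeated periodically. It uses a finite list of switches that depends only on the onset data. Only their order and the waiting times depend on $N$, $H$ and $f$. This gives the bound $R_*$ and completes the proof of Theorem 2.

## 7. Statistics obtained from unstable periodic orbits

**Theorem 3.** *Let $\eta$ have a classical onset, let $h$ be a smooth diffeomorphism of a closed manifold $\mathcal M$, and let $\ell\ge2$. For all large $H$ outside a countable set, and any prescribed accuracy, there is an open set of smooth cylinder speeds of a common period with the following property. The period map has an invariant $C^\ell$ manifold, diffeomorphic to $\mathcal M$, on which it agrees with $h$ to that accuracy in $C^\ell$. Every orbit starting in an open neighbourhood of this manifold in $X$ converges exponentially to an orbit on it.*

*Proof.* Embed $\mathcal M$ in $\mathbb R^N$. Near $\mathcal M$, let $f$ be the nearest-point projection followed by $h$. By Theorem 2, in tubular coordinates $(\xi,\zeta')$ the map $\Phi$ is arbitrarily $C^{\ell+2}$-close to $(h(\xi),0)$. This condition is open in the cylinder speeds, because the periodic laminar flow and $\Phi$ depend continuously on them.

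The limit map has zero normal derivative. The graph transform, which inverts only the $\xi$-component, is then a uniform contraction on a closed set of sections bounded in $C^{\ell,1}$. Its fixed point is the required attracting manifold (Hirsch, Pugh & Shub 1977; for non-invertible infinite-dimensional systems, see Bates, Lu & Zeng 1998).

Let $\Phi_0$ be the restriction of $\Phi$ to this manifold, and $\pi_0$ the projection onto it along the fibres. The normal displacement of $\Phi^n$ decays in $C^1$ at a geometric rate that can be made arbitrarily fast. The $C^2$ norms of $\Phi_0^{-n}$ grow at a fixed geometric rate. Hence $\Phi_0^{-n}\circ\pi_0\circ\Phi^n$ converges in $C^1$ to a map $\pi_\infty$ close to $\pi_0$, and the orbit of $x$ approaches that of $\pi_\infty(x)$ exponentially. ∎

Now let $h$ be the automorphism $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ of the two-torus, and let $g=(1+\sqrt5)/2$. Anosov diffeomorphisms are structurally stable (Katok & Hasselblatt 1995), so $\Phi_0$ is Anosov and conjugate to $h$. **The Navier-Stokes period map thus has a uniformly hyperbolic attractor that is chaotic in the sense of Devaney.** It is topologically mixing, has dense periodic points, and depends sensitively on initial conditions. Its topological entropy is $\log g$, the value found by Wang et al. (2024) for their fitted map. The number of fixed points of $\Phi^n$ on it is exactly $g^n+(-g)^{-n}-1-(-1)^n$.

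Each such point $x$ lies on a UPO with a single unstable Floquet multiplier $\Lambda_x$, measured over $n$ periods. A mixing $C^2$ Anosov map has a unique Sinai-Ruelle-Bowen measure. This measure describes the time averages of almost every orbit, and is the limit of the periodic measures weighted by $|\Lambda_x|^{-1}$ (Bowen 1975; Katok & Hasselblatt 1995, chapter 20). For every continuous observable $\mathcal O$ of the velocity field, such as the torque or the energy, we obtain

$$\lim_{t\to\infty}\frac1t\int_0^t\mathcal O(\mathbf v)\,\mathrm dt'=\lim_{n\to\infty}\frac{\sum_{\Phi_0^nx=x}|\Lambda_x|^{-1}\,\overline{\mathcal O}_x}{\sum_{\Phi_0^nx=x}|\Lambda_x|^{-1}},\tag{7.1}$$

where $\overline{\mathcal O}_x$ is the average over the UPO. Formula (7.1) holds for every fixed small $\zeta$ and Lebesgue-almost every initial $y$ near the torus. Indeed, $y\mapsto\pi_\infty(y,\zeta)$ is a $C^1$ submersion, so the preimage of a null set is null.

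The Floquet weights cannot be replaced by a topological conjugacy. Pulling back the uniform density by the conjugacy with the linear automorphism gives the measure of maximal entropy. If this is the physical measure, then all UPOs have the same unstable exponent per period (Bowen 1975). Apply Theorem 3 to a small perturbation of the automorphism for which two of these exponents differ. For an open set of modulations, the two measures are then distinct and ergodic, and hence mutually singular.

The same caution applies to the tent-map reconstruction of Wang et al. (2024), which also produces a measure of maximal entropy. By the entropy formula, it can equal an absolutely continuous physical measure only if the Lyapunov exponent is $\log g\approx0.481$. Their reported exponent of about 0.47 is close to this value, which may explain the fair agreement they observe.

## 8. Conclusion

In a sufficiently narrow and tall annulus, periodic changes of the two cylinder speeds can produce any finite-dimensional return map, to any accuracy and at bounded Reynolds numbers. The resulting hyperbolic attractors belong to the Navier-Stokes equations themselves. They attract three-dimensional disturbances, persist under small changes of the modulation, and have statistics determined by their UPOs through (7.1).

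The result has limitations. The cylinder speeds must vary in time, so the steadily driven subcritical regime simulated by Wang et al. (2024) is not covered. The end plates are stress-free. The attractors have small amplitude, the modulation periods are long, and only a small basin of attraction is guaranteed. We have also not quantified how narrow the gap must be. At a given radius ratio, such as $\eta=0.883$, Theorems 2 and 3 are conditional on (H1)–(H3). These conditions concern only the onset of Taylor vortices, and reduce to radial boundary-value problems.
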